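\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}
\newcommand{\md}[1]{\ (\mathrm{mod}\ #1)}
\newcommand{\sumstar}{\sideset{}{^*}\sum}
\DeclareMathOperator{\Kl}{Kl}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[$GL_3$ and Rankin--Selberg coefficients in progressions]{$GL_3$ and Rankin--Selberg coefficients in arithmetic progressions beyond the square-root barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Hecke eigenvalues of a $GL_3$ cusp form are equidistributed in all reduced residue classes, on average over suitably factorable moduli up to $X^{4/7-\eps}$. Among the moduli up to $X^{1/2+\delta}$, only a proportion $O(\delta)$ is excluded. On average over smooth moduli, we also pass the exponent $1/2$ for the Rankin--Selberg coefficients $\lambda_f(n)^2$ and for the ideal counting function of an $A_4$ or $S_4$ quartic field. All the estimates are unconditional and save a power of $X$, and the residue class may vary arbitrarily with the modulus.
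\end{abstract}

\maketitle

\section{Introduction}

\subsection{Statement of results}
Let $\pi$ be a unitary cuspidal automorphic representation of $GL_3$ over $\Q$, of conductor $N_\pi$, and write $L(w,\pi)=\sum_n\lambda(n)n^{-w}$. Fix a smooth function $V$ supported on $[1,2]$. The moduli of all progressions are assumed to be coprime to $N_\pi$. Our first result is the following estimate of Bombieri--Vinogradov type.

\begin{theorem}\label{thm:GL3}
Let $1\le D\le Q\le X$, and let $\mathcal Q(Q,D)$ be the set of moduli $q\le Q$ which are products of two integers, each at least $D$. Then for every $\eps>0$,
\begin{equation}\label{eq:GL3}
\sum_{q\in\mathcal Q(Q,D)}\ \max_{(a,q)=1}\Big|\sum_{n\equiv a\md q}\lambda(n)V\Big(\frac nX\Big)\Big|
\ll_{\pi,V,\eps}X^\eps\Big(\frac{Q^2}{D^{1/2}}+X^{1/2}Q^{7/8}\Big).
\end{equation}
\end{theorem}

The bound to beat is $X$, which reflects no cancellation at all. The functional equation and Deligne's estimate for hyper-Kloosterman sums give $X^\eps Q^2$, and the generalized Riemann hypothesis gives $X^{1/2+\eps}Q$. Both become trivial at $Q=X^{1/2}$. By contrast, \eqref{eq:GL3} saves a power of $X$ for $Q=X^\theta$ with any $1/2\le\theta<4/7$, as soon as $D$ exceeds $X^{4\theta-2}$ by a small power of $X$.

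For Eisenstein series on $GL_3$ the exponent $1/2$ can be passed for individual moduli. Friedlander and Iwaniec \cite{FI} did this for $d_3$. Their exponent was raised by Heath-Brown \cite{HB86}, by Fouvry, Kowalski and Michel \cite{FKMd3} for prime moduli, and by Sharma \cite{Sharma}, who reached $8/15$ for squarefree moduli. Kowalski, Michel and Sawin \cite{KMS} treated $1*\lambda_f$ for a $GL_2$ cusp form $f$. These works use the factorization of the coefficients as a Dirichlet convolution. The cuspidal case is singled out as a serious challenge by Kowalski, Lin and Michel \cite[\S1.2]{KLM}.

Theorem \ref{thm:GL3} resolves that problem on average over the large majority of moduli. It does not resolve it for any prescribed modulus, and it gives nothing for primes.

The mechanism of its proof is not new. Luo \cite{Luo} used a factorization of the modulus in the same way to prove non-vanishing of $GL_3$ twists, as did Li, Li and Lin \cite{LLL}. It also appears in the Type III estimates of \cite{Polymath} and in Maynard's estimate for $d_3$ with uniform residue classes \cite[Prop.~5.4]{Maynard}. We carry it out for cusp forms, arbitrary classes and arbitrary factorizations. See \cite{FoI,GM} for results of a similar kind on $GL_2$, and Blomer and Li \cite{BL} for a $GL_3$ average over all moduli without absolute values.

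Our second result concerns the degree four sequence $1*\lambda$. For an arithmetic function $F$, put
\begin{equation*}
E_F(X;q)=\max_{(a,q)=1}\Big|\sum_{n\equiv a\md q}F(n)V\Big(\frac nX\Big)-\frac1{\varphi(q)}\sum_{(n,q)=1}F(n)V\Big(\frac nX\Big)\Big|.
\end{equation*}

\begin{theorem}\label{thm:deg4}
Let $\eta=10^{-6}$, and let $\mathcal R(X)$ be the set of squarefree moduli $q\le X^{1/2+1/1000}$ with no prime factor larger than $X^\eta$. Then
\begin{equation}\label{eq:deg4}
\sum_{q\in\mathcal R(X)}E_{1*\lambda}(X;q)\ll_{\pi,V}X^{1-\eta}.
\end{equation}
\end{theorem}

The set $\mathcal R(X)$ contains a positive proportion of the integers up to $X^{1/2+1/1000}$. We have not optimized the constants.

For individual moduli the classical exponent of distribution of $1*\lambda$ is $2/5$. In level one it was improved to $21/52$ for prime moduli in \cite{KLM}, and to $25/61$ for prime powers by Zhu \cite{Zhu}. On average over the moduli, the large sieve stops at $1/2$.

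Our proof uses the dispersion method in the form given by Zhang \cite{Zhang}, which was applied to the divisor functions $d_k$ in \cite{WXZ}. In those papers the residue classes for different moduli are compatible with one another. We dispense with compatibility by means of Lemma \ref{lem:vdC}. This is a version, on a planar lattice, of the $q$-analogue of van der Corput's method due to Heath-Brown \cite{HB78,HB01} and Graham and Ringrose \cite{GR}.

We turn to some consequences of the two theorems.

\begin{corollary}[Almost all moduli]\label{cor:almostall}
Let $1/2\le\theta<6/11$ and $C>\log\frac{\theta}{2-3\theta}$. There is $\kappa>0$ such that, for large $X$, the bound
\begin{equation}\label{eq:individual}
\max_{(a,q)=1}\Big|\sum_{n\equiv a\md q}\lambda(n)V\Big(\frac nX\Big)\Big|\le\frac{X^{1-\kappa}}q
\end{equation}
holds for all moduli $q\le X^\theta$ with at most $CX^\theta$ exceptions.
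\end{corollary}

For $\theta=1/2+\delta$ the exceptional proportion is at most $8\delta+O(\delta^2)$. At $\theta=8/15$ it is less than $0.29$.

\begin{corollary}[Rankin--Selberg coefficients]\label{cor:RS}
Let $f$ be a holomorphic or Maass Hecke cusp form for $SL_2(\Z)$, and let $F(n)=\lambda_f(n)^2$. Then
\[
\sum_{q\in\mathcal R(X)}E_F(X;q)\ll_{f,V}X^{1-\eta}.
\]
\end{corollary}

The Ramanujan--Petersson conjecture is not needed in the Maass case.

\begin{corollary}\label{cor:quartic}
Let $K$ be a quartic field whose normal closure has Galois group $A_4$ or $S_4$, and let $r_K(n)$ be the number of integral ideals of norm $n$. Then, summing over moduli coprime to the discriminant of $K$,
\[
\sum_{q\in\mathcal R(X)}E_{r_K}(X;q)\ll_{K,V}X^{1-\eta}.
\]
\end{corollary}

The corollaries are proved in Section \ref{sec:corollaries}.

\subsection{Notations}
The letter $\eps$ stands for a small positive number that may vary from line to line. Implied constants may depend on $\eps$, on $\pi$, and on bounds for finitely many derivatives of $V$. We write $r\sim R$ for $R\le r<2R$, and put $e(x)=e^{2\pi ix}$ and $e_c(x)=e(x/c)$. The divisor function is $\tau$, and $q^\sharp=\prod_{p^j\|q,\ j\ge2}p^j$ is the powerful part of $q$. An integer is $y$-smooth if its prime factors are at most $y$. A star on a character sum restricts it to primitive characters.

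\subsection{Outline of the Proof}
Both theorems come from estimates for the sums
\begin{equation}\label{eq:Bdef}
\mathcal B(M,N;q,a)=\mathop{\sum_{m\le M}\sum_n}_{mn\equiv a\md q}\lambda(n)V\Big(\frac nN\Big),
\end{equation}
with $MN\asymp X$. Theorem \ref{thm:GL3} is the case $M=1$. In this sketch we ignore factors $X^\eps$. Take $q=rs$ with $r\sim R$, $s\sim S$ and $Q=RS$, and set $H=Q^2/X$. The class $a$ depends on $q$.

Suppose first that $M$ is small. The functional equation turns \eqref{eq:Bdef} into an expression of the shape
\[
\Big(\frac NQ\Big)^{1/2}\sum_{m\le M}\ \sum_{n\le Q^3/N}\frac{\overline{\lambda(n)}}{\sqrt n}\Kl_3(a\overline mn;rs).
\]
We apply Cauchy's inequality with $n,r$ outside and $m,s$ inside, followed by Poisson summation in $n$. The zero frequency is acceptable if $S>MH^2$. The other frequencies are acceptable if $R>M^2H^2$, by square-root cancellation in correlations of hyper-Kloosterman sums. For $M=1$ these conditions allow any $Q<X^{4/7}$. For $Q$ near $X^{1/2}$ they allow $M$ to be almost $X^{1/6}$.

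For larger $M$ we treat $\lambda(n)$ as an arbitrary coefficient and take $R$ slightly smaller than $M$. After Cauchy's inequality and Poisson summation, we must save a factor $H$ in sums of the form
\begin{equation}\label{eq:sketch}
\sum_{\substack{m_1,m_2\le M\\ m_2\equiv um_1\md r}}e_r(b\overline{m_1})\Phi_1(m_1)\Phi_2(m_2),
\end{equation}
where $\Phi_i$ has period $s_i$. With compatible residue classes one has $u=1$, and \eqref{eq:sketch} is essentially a short exponential sum in one variable. In our situation $u$ is arbitrary, so the summation runs over a lattice of unknown shape.

Restricting to lines in this lattice could shorten the sums to length $M^{1/2}$. We instead difference along lattice vectors, one of whose coordinates is divisible by a chosen factor of $s_1$ or $s_2$. Each step removes a factor almost as large as $M$. Five steps and Weil's bound modulo $r$ give a saving when $s_i<M^3$, that is, when $M$ is somewhat larger than $X^{1/8}$. The two ranges of $M$ therefore overlap.

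\section{Preliminaries and background}

\subsection{The functional equation}
By Rankin--Selberg theory \cite{JS}, the Satake parameters of $\pi$ at a prime $p\nmid N_\pi$ have absolute value at most $p^{1/2}$, and
\begin{equation}\label{eq:RS}
\sum_{n\le x}|\lambda(n)|^2\ll x^{1+\eps}.
\end{equation}
Let $\chi$ be a primitive character of conductor $c\ge1$ coprime to $N_\pi$, and put $\epsilon_\chi=c^{-1/2}\sum_{x\md c}\chi(x)e_c(x)$. The function $L(w,\pi\otimes\chi)$ is entire and of polynomial growth in vertical strips. Its functional equation (see \cite{JPSS,LRS}) can be written as
\begin{equation}\label{eq:FE}
L(1-w,\pi\otimes\chi)=\omega(c)\chi(N_\pi)\epsilon_\chi^3\,c^{3(w-1/2)}\big(\gamma_0(w)+\chi(-1)\gamma_1(w)\big)L(w,\widetilde\pi\otimes\overline\chi).
\end{equation}
Here $\omega(c)$ has absolute value $1$ and is independent of $\chi$. The functions $\gamma_0,\gamma_1$ depend only on $\pi$. They are holomorphic for $\operatorname{Re}w\ge1/2$, with polynomial growth in vertical strips there.

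\begin{lemma}\label{lem:dual}
For $\chi$ as above and $Z>0$,
\[
\sum_n\lambda(n)\chi(n)V\Big(\frac nZ\Big)=\omega(c)\epsilon_\chi^3Z^{1/2}\sum_{j=0}^1\chi((-1)^jN_\pi)\sum_n\frac{\overline{\lambda(n)\chi(n)}}{\sqrt n}V_j\Big(\frac{nZ}{c^3}\Big),
\]
where, with $\widetilde V$ the Mellin transform of $V$ and any $\sigma\ge1/2$,
\begin{equation}\label{eq:Vj}
V_j(x)=\frac1{2\pi i}\int_{(\sigma)}\widetilde V(1-w)\gamma_j(w)x^{1/2-w}\,dw.
\end{equation}
\end{lemma}

\begin{proof}
The left side equals $\frac1{2\pi i}\int_{(-1)}\widetilde V(1-w)Z^{1-w}L(1-w,\pi\otimes\chi)\,dw$. Move the line to $\operatorname{Re}w=2$, apply \eqref{eq:FE}, and expand the Dirichlet series.
\end{proof}

\subsection{Poisson summation}
Fix a nonnegative Schwartz function $W$ with $W\ge1$ on $[0,1]$ and with $\widehat W$ supported on $[-1,1]$. If $G$ has period $\ell$ and $L>0$, then
\begin{equation}\label{eq:Poisson}
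\sum_{n\in\Z}G(n)W\Big(\frac nL\Big)=\frac L\ell\sum_{|h|\le\ell/L}\widehat W\Big(\frac{hL}\ell\Big)\sum_{x\md\ell}G(x)e_\ell(hx).
\end{equation}

\subsection{Hyper-Kloosterman sums}
For $c\ge1$ define
\begin{equation}\label{eq:Kdef}
K_c(x)=\frac{\sqrt c}{\varphi(c)}\sumstar_{\chi\md c}\epsilon_\chi^3\,\overline\chi(x).
\end{equation}
Orthogonality of characters and the factorization of Gauss sums give
\begin{equation}\label{eq:Kprops}
\sum_{x\md c}|K_c(x)|^2\le c,\qquad K_{c_1c_2}(x)=K_{c_1}(\overline{c_2}^3x)K_{c_2}(\overline{c_1}^3x)\quad\text{if }(c_1,c_2)=1.
\end{equation}
For a prime $p\nmid x$, adding and subtracting the principal character shows that
\begin{equation}\label{eq:Kp}
K_p(x)=\Kl_3(x;p)+\frac1{p(p-1)},\qquad \Kl_3(x;p)=\frac1p\sum_{x_1x_2x_3\equiv x\md p}e_p(x_1+x_2+x_3).
\end{equation}
We use the following consequence of Deligne's work: if $p\nmid a_1a_2h$, then
\begin{equation}\label{eq:Deligne}
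\sum_{x\in\F_p^\times}\Kl_3(a_1x;p)\overline{\Kl_3(a_2x;p)}e_p(hx)\ll p^{1/2},
\end{equation}
with an absolute constant. See \cite[\S6]{Polymath} or \cite[Cor.~3.2]{FKMsp}. Estimates of this kind go back to the appendix of Birch and Bombieri to \cite{FI}.

\begin{lemma}\label{lem:correlation}
Let $(a_i,c_i)=1$ and $\ell=[c_1,c_2]$. For every integer $h$,
\[
\sum_{x\md\ell}K_{c_1}(a_1x)\overline{K_{c_2}(a_2x)}e_\ell(hx)\ll\ell^{1/2+\eps}(h,\ell)^{1/2}(c_1^\sharp c_2^\sharp)^{1/2}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:Kprops} and the Chinese remainder theorem, it is enough to treat $c_1,c_2$ that are powers of one prime $p$, with an absolute constant in place of $\ell^\eps$. Cauchy's inequality and \eqref{eq:Kprops} bound the sum by $\ell$. This suffices if $p^2\mid\ell$ or $p\mid h$.

Now let $\ell=p\nmid h$. If $c_1=c_2=p$, use \eqref{eq:Kp} and \eqref{eq:Deligne}. If one of the $c_i$ is $1$, use \eqref{eq:Kp} and Weil's bound in the identity
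\[
\sum_{x\in\F_p^\times}\Kl_3(ax;p)e_p(hx)=\sum_{x\in\F_p^\times}e_p(x-a\overline{hx})-\frac1p.\qedhere
\]
\end{proof}

\subsection{Some elementary estimates}
For $H>0$ and $Q\ge1$ we have
\begin{equation}\label{eq:elementary}
\sum_{0<|h|\le H}(h,\ell)\le2H\tau(\ell),\qquad\sum_{q\le Q}(q^\sharp)^{1/2}\ll Q^{1+\eps}.
\end{equation}
The second bound holds because there are $O(x^{1/2})$ powerful numbers up to $x$. If $(k,\ell)=1$, M\"obius inversion gives
\begin{equation}\label{eq:count}
\#\{m\le M:\ m\equiv b\md\ell,\ (m,k)=1\}=\frac{M\varphi(k)}{\ell k}+O(\tau(k)).
\end{equation}

\begin{lemma}\label{lem:smooth}
Let $q$ be $y$-smooth and $A\ge1$. Then either $q\le A$, or $q$ has a divisor in $(A/y,A]$. Consequently, if $A_1,A_2,A_3\ge1$ and $y^2q\le A_1A_2A_3$, then $q=t_1t_2t_3$ with $t_i\le A_i$.
\end{lemma}

\begin{proof}
For the first assertion take the largest divisor of $q$ not exceeding $A$. For the second, apply the first twice.
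\end{proof}

\section{Initial setup}

\subsection{The basic estimate}
Sections 3--5 establish the following bound for the sums \eqref{eq:Bdef}.

\begin{proposition}\label{prop:A}
Let $1\le M,R,S\le4X$ and $1/2\le N\le4X$. Then
\begin{equation}\label{eq:A}
\sum_{r\le R}\sum_{s\le S}\max_{(a,rs)=1}|\mathcal B(M,N;rs,a)|\ll X^\eps\Big(M^{1/2}R^2S^{3/2}+M(RS)^{3/2}+MN^{1/2}R^{3/4}S\Big).
\end{equation}
\end{proposition}

The integers $r$ and $s$ need not be coprime or squarefree. The right side of \eqref{eq:A} increases with $R$ and $S$, so it is enough to prove the same bound for
\[
\mathcal S=\sum_{r\sim R}\sum_{s\sim S}\max_{(a,rs)=1}|\mathcal B(M,N;rs,a)|.
\]
During this proof we write $Q=RS$.

\subsection{Passing to primitive characters}
Let $q=rs$. Sorting the characters modulo $q$ by conductor gives
\begin{equation}\label{eq:characters}
\mathcal B(M,N;q,a)=\frac1{\varphi(q)}\sum_{ck=q}\ \sumstar_{\chi\md c}\overline\chi(a)\sum_{\substack{m\le M\\(m,k)=1}}\chi(m)\sum_{(n,k)=1}\lambda(n)\chi(n)V\Big(\frac nN\Big).
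\end{equation}
Define $\mu_k(d)$ by $\prod_{p\mid k}L_p(w,\pi)^{-1}=\sum_{d\mid k^3}\mu_k(d)d^{-w}$. Then
\begin{equation}\label{eq:coprime}
\sum_{(n,k)=1}\lambda(n)\chi(n)V\Big(\frac nN\Big)=\sum_{d\mid k^3}\mu_k(d)\chi(d)\sum_n\lambda(n)\chi(n)V\Big(\frac{dn}N\Big),
\end{equation}
and the bound on the Satake parameters gives
\begin{equation}\label{eq:muk}
\sum_{d\mid k^3}|\mu_k(d)|d^{-1/2}\le\prod_{p\mid k}8\ll k^\eps.
\end{equation}

\section{Summation formulas}

\subsection{Reduction to a norm}
Define
\begin{equation}\label{eq:norm}
\mathcal N(L,M,R,S)=\sup_{\alpha,\beta}\ \sum_{r\le R}\sum_{s\le S}\max_{(a,rs)=1}\Big|\sum_{\substack{m\le M\\(m,rs)=1}}\sum_{n\le L}\alpha_m\beta_nK_{rs}(a\overline mn)\Big|,
\end{equation}
where the supremum is over sequences with $|\alpha_m|\le1$ and $\sum_n|\beta_n|^2\le1$.

\begin{proposition}\label{prop:reduction}
With $L=X^\eps Q^3/N$, we have
\[
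\mathcal S\ll X^\eps\Big(\frac NQ\Big)^{1/2}\sum_{k_1<2R}\ \sum_{k_2<2S}\frac1{(k_1k_2)^{1/2}}\,\mathcal N\Big(L,M,\frac{2R}{k_1},\frac{2S}{k_2}\Big)+X^{-10}.
\]
\end{proposition}

\begin{proof}
Insert \eqref{eq:coprime} in \eqref{eq:characters}, where only $d$ coprime to $c$ contribute. Apply Lemma \ref{lem:dual} with $Z=N/d$. Since $c^3d\le q^3\le64Q^3$, taking $\sigma$ large in \eqref{eq:Vj} shows that the terms $n>L$ contribute $O(X^{-10})$ to $\mathcal S$. For the other terms take $\sigma=1/2$.

The sum over $\chi$ is now
\[
\sumstar_{\chi\md c}\epsilon_\chi^3\,\overline\chi(an)\chi(\pm N_\pi dm)=\frac{\varphi(c)}{\sqrt c}K_c(\pm a\overline{N_\pi d}\,\overline mn)
\]
for $(m,c)=1$, and it is zero otherwise. By \eqref{eq:muk}, the factorization $q=ck$ therefore contributes to $\max_a|\mathcal B(M,N;q,a)|$ an amount
\[
\ll X^\eps\Big(\frac N{Qk}\Big)^{1/2}\int_{-\infty}^\infty\max_{(a,c)=1}\Big|\sum_{\substack{m\le M\\(m,ck)=1}}\sum_{n\le L}\frac{\overline{\lambda(n)}}{n^{1/2+it}}K_c(a\overline mn)\Big|\frac{dt}{1+t^2}.
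\]

Given $c\mid rs$, put $r'=(c,r)$ and $s'=c/r'$. Then $s'\mid s$, so $r=r'k_1$ and $s=s'k_2$ with $k=k_1k_2$. For fixed $k_1,k_2,t$, the sum over $r'\le2R/k_1$ and $s'\le2S/k_2$ has the shape \eqref{eq:norm}, with $\alpha_m=\one_{(m,k)=1}$. The coefficients in $n$ have $\ell^2$ norm $O(X^\eps)$ by \eqref{eq:RS}.
\end{proof}

\subsection{The norm bound and the proof of Theorem \ref{thm:GL3}}
We prove the next estimate in Section \ref{sec:norm}.

\begin{theorem}\label{thm:norm}
For $L>0$ and $M,R,S\ge1$,
\[
\mathcal N(L,M,R,S)\ll(RS)^\eps\Big(R(LMS)^{1/2}+M(LR)^{1/2}+MR^{5/4}S^{3/2}\Big).
\]
\end{theorem}

Insert this bound in Proposition \ref{prop:reduction}. Up to a factor $X^\eps$, the three terms contribute
\[
M^{1/2}R^2S^{3/2}\sum_{k_1,k_2}\frac1{k_1^{3/2}k_2},\qquad
MR^{3/2}S\sum_{k_1,k_2}\frac1{k_1k_2^{1/2}},\qquad
MN^{1/2}R^{3/4}S\sum_{k_1,k_2}\frac1{k_1^{7/4}k_2^2}.
\]
Summing over $k_1<2R$ and $k_2<2S$ proves Proposition \ref{prop:A}.

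To deduce Theorem \ref{thm:GL3}, we may assume $D\le Q^{1/2}$, since otherwise the sum is empty. Write each $q\in\mathcal Q(Q,D)$ as $rs$ with $D\le s\le r$. Then $S/2<s\le S$ and $r\le2Q/S$ for some power of two $S\in[D,2Q^{1/2}]$. For each $S$, Proposition \ref{prop:A} with $M=1$, $N=X$ and $R=2Q/S$ gives the bound
\[
X^\eps\big(Q^2S^{-1/2}+Q^{3/2}+X^{1/2}Q^{3/4}S^{1/4}\big)\ll X^\eps\big(Q^2D^{-1/2}+X^{1/2}Q^{7/8}\big).
\]
This proves \eqref{eq:GL3}.

\section{Estimating the norm: proof of Theorem \ref{thm:norm}}\label{sec:norm}

\subsection{Duality}
Fix $\alpha$, $\beta$ and $r$. For each $s$ let $a_s$ attain the maximum in \eqref{eq:norm}, and put
\[
G_s(n)=\sum_{\substack{m\le M\\(m,rs)=1}}\alpha_mK_{rs}(a_s\overline mn).
\]
For suitable $z_s$ of absolute value $1$, Cauchy's inequality gives
\begin{equation}\label{eq:duality}
\Big(\sum_{s\le S}\Big|\sum_{n\le L}\beta_nG_s(n)\Big|\Big)^2\le\sum_{n\in\Z}W\Big(\frac nL\Big)\Big|\sum_{s\le S}z_sG_s(n)\Big|^2\le\sum_{s_1,s_2\le S}|\mathcal C(s_1,s_2)|,
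\end{equation}
where $\mathcal C(s_1,s_2)=\sum_nW(n/L)G_{s_1}(n)\overline{G_{s_2}(n)}$. We evaluate $\mathcal C(s_1,s_2)$ by \eqref{eq:Poisson}, with $\ell=[rs_1,rs_2]\le RS^2$.

\subsection{The zero frequency}
The function $G_s$ is a linear combination of primitive characters of conductor $rs$. Hence the term $h=0$ vanishes unless $s_1=s_2$. When $s_1=s_2=s$ and $c=rs$, it equals
\begin{equation}\label{eq:zero}
\frac{L\widehat W(0)}{\varphi(c)}\sumstar_{\chi\md c}\Big|\sum_{m\le M}\alpha_m\chi(m)\Big|^2\ll LM\Big(1+\frac M{rs}\Big).
\end{equation}
The last bound follows by extending the sum to all characters modulo $c$.

\subsection{The nonzero frequencies}
Open the two sums over $m$ and apply Lemma \ref{lem:correlation}. By the first bound in \eqref{eq:elementary}, the terms $h\ne0$ contribute to $\mathcal C(s_1,s_2)$ an amount
\begin{equation}\label{eq:nonzero}
\ll M^2(RS^2)^{1/2+\eps}\big((rs_1)^\sharp(rs_2)^\sharp\big)^{1/2}.
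\end{equation}
Insert \eqref{eq:zero} and \eqref{eq:nonzero} in \eqref{eq:duality}, take square roots, and sum over $r$. We obtain
\[
\mathcal N(L,M,R,S)\ll(RS)^\eps\sum_{r\le R}\Big((LMS)^{1/2}+M\Big(\frac Lr\Big)^{1/2}+MR^{1/4}S^{1/2}\sum_{s\le S}((rs)^\sharp)^{1/2}\Big).
\]
The divisor bound and the second bound in \eqref{eq:elementary} complete the proof of Theorem \ref{thm:norm}.

\section{Proof of Theorem \ref{thm:deg4}}

\subsection{Differencing on a lattice}
For squarefree $s$, call a function $\Phi$ on $\Z$ \emph{split modulo $s$} if $\Phi=\prod_{p\mid s}\Phi_p$, where each $\Phi_p$ has period $p$ and $|\Phi_p|\le1$.

\begin{lemma}\label{lem:vdC}
Let $r,s_1,s_2$ be squarefree, with $(r,s_1s_2)=1$ and $r\le M$. Let $\Delta\ge1$, and suppose that
\[
s_1=t_1t_2t_6,\qquad s_2=t_3t_4t_5,\qquad t_j\le r\Delta^{-2^j}\quad(1\le j\le6).
\]
Let $\Phi_i$ be split modulo $s_i$. Then, for all integers $b$ and $u$ with $(u,r)=1$,
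\begin{equation}\label{eq:vdC}
\sum_{\substack{m_1,m_2\le M,\ (m_1,r)=1\\ m_2\equiv um_1\md r}}e_r(b\overline{m_1})\Phi_1(m_1)\Phi_2(m_2)\ll(b,r)\frac{M^{2+\eps}}{r\Delta}.
\end{equation}
\end{lemma}

\begin{proof}
Let $\Lambda=\{(m_1,m_2)\in\Z^2:m_2\equiv um_1\md r\}$. Since $r\le M$, a box with sides at most $2M$ contains $O(M^2/r)$ points of $\Lambda$. For $0\le j\le5$, a \emph{sum of level $j$} will mean an expression
\[
T_j=\frac r{M^2}\sum_{\mathbf m\in\Lambda\cap B}\Psi(m_1)\Phi_1(m_1)\Phi_2(m_2).
\]
Here $B$ is a product of two intervals of length at most $M$, and $\Psi$ has period $r$ with $|\Psi|\le1$. The function $\Phi_i$ is split modulo the integer obtained by deleting $t_1,\dots,t_j$ from the above factorization of $s_i$. Every such sum is $O(1)$. The left side of \eqref{eq:vdC} is $M^2T_0/r$, with $\Psi(m)=\one_{(m,r)=1}e_r(b\overline m)$.

\emph{One differencing step.} Let $1\le j\le5$ and $K_j=\lfloor\Delta^{2^j}\rfloor$. For $1\le k\le K_j$ define $\mathbf v_k\in\Lambda$ by
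\[
\mathbf v_k=\begin{cases}(t_jk,\ \langle ut_jk\rangle),&j=1,2,\\ (\langle\overline ut_jk\rangle,\ t_jk),&j=3,4,5,\end{cases}
\]
where $\langle x\rangle$ is the least nonnegative residue of $x$ modulo $r$. Both coordinates lie in $[0,r]$. If $v_k$ denotes the first coordinate, then
\begin{equation}\label{eq:gcdshift}
(v_k-v_{k'},r)=(k-k',r).
\end{equation}

Write the summand of $T_{j-1}$ as $F_0(\mathbf m)F(\mathbf m)$. Here $F_0$ is the part belonging to $t_j$ of $\Phi_1$ (for $j\le2$) or of $\Phi_2$ (for $j\ge3$), and $F$ includes the indicator of $B$. Since $F_0$ is invariant under translation by each $\mathbf v_k$,
\[
T_{j-1}=\frac r{M^2K_j}\sum_{\mathbf m\in\Lambda}F_0(\mathbf m)\sum_{k\le K_j}F(\mathbf m+\mathbf v_k).
\]
The variable $\mathbf m$ is confined to a box with sides at most $2M$. Cauchy's inequality gives
\begin{equation}\label{eq:step}
|T_{j-1}|^2\ll\Delta^{-2^j}+\frac1{K_j^2}\sum_{k\ne k'}|T_j(k,k')|,
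\end{equation}
where $T_j(k,k')=rM^{-2}\sum_{\mathbf m\in\Lambda}F(\mathbf m+\mathbf v_k)\overline{F(\mathbf m+\mathbf v_{k'})}$. This is a sum of level $j$, in which $\Psi(m)$ has been replaced by $\Psi(m+v_k)\overline{\Psi(m+v_{k'})}$.

Applying \eqref{eq:step} five times, together with H\"older's inequality, we get
\begin{equation}\label{eq:fivesteps}
|T_0|^{32}\ll\Delta^{-32}+\frac1{(K_1\cdots K_5)^2}\sum_{k_1\ne k_1'}\cdots\sum_{k_5\ne k_5'}|T_5|.
\end{equation}

\emph{The complete sums.} In each $T_5$ we have, for some integer $x_0$ and some $\mathbf d\in\Z^5$,
\[
\Psi(m)=e_r\Big(b\sum_{\boldsymbol\nu\in\{0,1\}^5}(-1)^{|\boldsymbol\nu|}\,\overline{m+x_0+\boldsymbol\nu\cdot\mathbf d}\Big),
\]
with the convention that $\Psi(m)=0$ if one of the inverses does not exist. By \eqref{eq:gcdshift}, $(d_j,r)=(k_j-k_j',r)$.

Let $p\mid r$ with $p>5$ and $p\nmid bd_1\cdots d_5$. The residues of the rational function $\sum_{\boldsymbol\nu}(-1)^{|\boldsymbol\nu|}(m+x_0+\boldsymbol\nu\cdot\mathbf d)^{-1}$ over $\F_p$ are the coefficients of $\prod_j(1-z^{d_j})$ in
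\[
\F_p[z]/(z^p-1)=\F_p[z]/((z-1)^p).
\]
This product is $(z-1)^5$ times a unit, so it is nonzero. Thus the rational function has a simple finite pole, and Weil's bound applies to it after the addition of any linear function. Using the trivial bound at the other primes, we find
\begin{equation}\label{eq:complete}
\max_h\Big|\sum_{m\md r}\Psi(m)e_r(hm)\Big|\ll r^{1/2+\eps}\,\Gamma,\qquad\Gamma=(b,r)\prod_{j=1}^5(k_j-k_j',r).
\end{equation}

\emph{Completion.} Expand $\Psi$ in additive characters modulo $r$ and sum the geometric series. By \eqref{eq:complete}, for every real $\xi$ and every interval $I$ of length at most $M$,
\[
\sum_{m\in I}\Psi(m)e(\xi m)\ll M^{1+\eps}r^{-1/2}\,\Gamma.
\]
In $T_5$ we have $\Phi_2=1$, and $\Phi_1$ has period $t_6$. So $\Phi_1$ is a combination of additive characters whose coefficients have $\ell^1$ norm at most $t_6^{1/2}$. If $B=I_1\times I_2$, the number of $m_2\in I_2$ with $m_2\equiv um_1\md r$ is a combination of additive characters in $m_1$ whose coefficients have $\ell^1$ norm $O(M^{1+\eps}/r)$. Therefore
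\[
T_5\ll M^\eps(t_6/r)^{1/2}\,\Gamma\le M^\eps\Delta^{-32}\,\Gamma.
\]
By \eqref{eq:elementary} and \eqref{eq:fivesteps}, we conclude that $|T_0|^{32}\ll M^\eps(b,r)\Delta^{-32}$. This implies \eqref{eq:vdC}.
\end{proof}

\subsection{Dispersion}
Let $(\beta_n)$ be supported on $1\le n\le N$, with $\sum|\beta_n|^2\le N$. Put
\[
\mathcal D(q,a)=\sum_{m\le M}\sum_n\beta_n\Big(\one_{mn\equiv a\md q}-\frac{\one_{(mn,q)=1}}{\varphi(q)}\Big).
\]
Applying \eqref{eq:count} to the sum over $m$ gives
\begin{equation}\label{eq:Dtrivial}
\mathcal D(q,a)\ll Nq^\eps.
\end{equation}

\begin{proposition}\label{prop:B}
Let $M,N,R,S,y,\Delta\in[1,4X]$ satisfy
\begin{equation}\label{eq:Bconditions}
2R\le M,\qquad\Delta^{64}\le R,\qquad2y^2S\Delta^{70}\le R^3.
\end{equation}
Then, summing over the pairs for which $rs$ is squarefree and $y$-smooth,
\[
\sum_{r\sim R}\sum_{s\sim S}\max_{(a,rs)=1}|\mathcal D(rs,a)|\ll X^\eps MN\Big(\frac RM+\frac{RS^2}{N\Delta}\Big)^{1/2}.
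\]
\end{proposition}

\begin{proof}
Fix $r$, and let $a_s$ attain the maximum for the modulus $rs$. Define
\[
P_s(n;b)=\one_{n\equiv b\md s}-\frac{\one_{(n,s)=1}}{\varphi(s)},\qquad
w_s(n)=\sum_{\substack{m\le M\\(m,rs)=1}}\one_{n\equiv a_s\overline m\md r}\,P_s(n;a_s\overline m).
\]
By \eqref{eq:count},
\[
\mathcal D(rs,a_s)-\sum_n\beta_nw_s(n)=\frac1{\varphi(s)}\sum_{(n,rs)=1}\beta_n\sum_{\substack{m\le M\\(m,s)=1}}\Big(\one_{m\equiv a_s\overline n\md r}-\frac{\one_{(m,r)=1}}{\varphi(r)}\Big)\ll\frac{X^\eps N}S.
\]
These errors sum to $O(X^\eps RN)$, which is acceptable since $R\le M$. As in \eqref{eq:duality},
\begin{equation}\label{eq:dispersion}
\Big(\sum_s\Big|\sum_n\beta_nw_s(n)\Big|\Big)^2\le N\sum_{s_1,s_2}|\mathcal U(s_1,s_2)|,\qquad\mathcal U(s_1,s_2)=\sum_{n\in\Z}W\Big(\frac nN\Big)w_{s_1}(n)w_{s_2}(n).
\end{equation}
Write $g=(s_1,s_2)$, $s_0=[s_1,s_2]$ and $\ell=rs_0$. Put $a_i=a_{s_i}$, and let $u\equiv a_2\overline{a_1}\md{rg}$. Opening $w_{s_1},w_{s_2}$ and applying \eqref{eq:Poisson}, we obtain
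\begin{equation}\label{eq:U}
\mathcal U(s_1,s_2)=\frac N\ell\sum_{|h|\le\ell/N}\widehat W\Big(\frac{hN}\ell\Big)\sum_{\substack{m_i\le M,\ (m_i,rs_i)=1\\ m_2\equiv um_1\md r}}e_r(ha_1\overline{s_0m_1})\,J_h(m_1,m_2),
\end{equation}
where
\[
J_h(m_1,m_2)=\sum_{x\md{s_0}}P_{s_1}(x;a_1\overline{m_1})P_{s_2}(x;a_2\overline{m_2})e_{s_0}(h\overline rx).
\]

\emph{The term $h=0$.} Multiplying out gives $J_0(m_1,m_2)=\one_{m_2\equiv um_1\md g}-1/\varphi(g)$. For fixed $m_1$, \eqref{eq:count} evaluates the sum over $m_2$ as
\[
\frac M{rg}\cdot\frac{\varphi(s_2/g)}{s_2/g}-\frac M{r\varphi(g)}\cdot\frac{\varphi(s_2)}{s_2}+O(\tau(s_2)).
\]
The two main terms cancel because $s_2$ is squarefree. Hence $h=0$ contributes $O(X^\eps MNg/(RS^2))$ to \eqref{eq:U}.

\emph{The terms $h\ne0$.} The function $P_{s_i}(\cdot\,;a_i\overline{m_i})$ is a difference of two probability measures on $\Z/s_i\Z$. Each is a product over $p\mid s_i$ of probability measures $\nu_{i,p}$ on $\F_p$, and $\nu_{i,p}$ depends on $m_i$ only modulo $p$. So $J_h$ is a signed sum of four terms, each a product over $p\mid s_0$.

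Write $\widehat\nu(v)=\sum_x\nu(x)e_p(vx)$, so that $|\widehat\nu|\le1$. If $p$ divides only $s_i$, the local factor is a value of $\widehat\nu_{i,p}$. If $p\mid g$, the local factor is
\[
\sum_{x\md p}\nu_{1,p}(x)\nu_{2,p}(x)e_p(h'x)=\frac1p\sum_{v\md p}\widehat\nu_{1,p}(v)\,\widehat\nu_{2,p}(h'-v)
\]
for some $h'$ independent of $m_1,m_2$. It follows that each of the four terms is an average of functions $\Phi_1(m_1)\Phi_2(m_2)$ with $\Phi_i$ split modulo $s_i$. The condition $(m_i,s_i)=1$ can be included in $\Phi_i$.

By \eqref{eq:Bconditions} and Lemma \ref{lem:smooth}, the integers $s_1$ and $s_2$ factor as required in Lemma \ref{lem:vdC}, since $2+4+64=70$ and $8+16+32<70$. So the inner sum in \eqref{eq:U} is $O(X^\eps(h,r)M^2/(R\Delta))$. By \eqref{eq:elementary}, the terms $h\ne0$ contribute $O(X^\eps M^2/(R\Delta))$.

Since $\sum_{s_1,s_2\sim S}(s_1,s_2)\ll S^{2+\eps}$, we have shown that
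\[
\sum_{s_1,s_2}|\mathcal U(s_1,s_2)|\ll X^\eps\Big(\frac{MN}R+\frac{M^2S^2}{R\Delta}\Big).
\]
Insert this in \eqref{eq:dispersion}, take square roots, and sum over $r\sim R$.
\end{proof}

\subsection{Final steps}
Theorem \ref{thm:deg4} is the case $Y=X$ of the following statement. The extra parameter is needed for Corollary \ref{cor:RS}.

\begin{proposition}\label{prop:final}
For $X^{0.995}\le Y\le X$,
\begin{equation}\label{eq:final}
\sum_{q\in\mathcal R(X)}E_{1*\lambda}(Y;q)\ll(XY)^{1/2}X^{-3\eta/2+\eps}.
\end{equation}
\end{proposition}

\begin{proof}
We may take $X$ large. Open the convolution as a sum over $m$ and $n$. Insert a smooth partition of unity $1=\sum_NU(n/N)$, where $U$ is supported on $[1,2]$ and $N\ge1/2$ runs over powers of $\sqrt2$. Then separate the variables by
\[
V\Big(\frac{mn}Y\Big)=-\int_0^\infty\one_{m\le M}\,\frac{Mn}YV'\Big(\frac{Mn}Y\Big)\frac{dM}M.
\]
Only $M\ge1$ with $Y/2\le MN\le2Y$ contribute. The weight attached to $n$ is a smooth function of $n/N$, supported on $[1,2]$, whose derivatives are bounded independently of $M$ and $N$. We again call it $V$. It now suffices to prove the bound \eqref{eq:final} for
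\[
\mathcal E=\sum_{q\in\mathcal R(X)}\max_{(a,q)=1}\Big|\mathcal B(M,N;q,a)-\frac1{\varphi(q)}\sum_{\substack{b\md q\\(b,q)=1}}\mathcal B(M,N;q,b)\Big|.
\]
Note that $(XY)^{1/2}\ge X^{0.9975}$.

\emph{Case 1: $M\le X^{0.162}$.} Take $S=X^{0.172}$ and $R=X^{0.329+\eta}$. By Lemma \ref{lem:smooth}, every $q\in\mathcal R(X)$ is a product $rs$ with $r\le R$ and $s\le S$. Each summand of $\mathcal E$ is at most $2\max_a|\mathcal B(M,N;q,a)|$. Since $MN^{1/2}\asymp(MY)^{1/2}$, Proposition \ref{prop:A} gives
\[
\mathcal E\ll X^{2\eta+\eps}\big(X^{0.997}+X^{0.9135}+Y^{1/2}X^{0.49975}\big),
\]
which is acceptable.

\emph{Case 2: $M>X^{0.162}$.} By \eqref{eq:RS}, we may apply \eqref{eq:Dtrivial} and Proposition \ref{prop:B} to $\beta_n=\lambda(n)V(n/N)$, with $2N$ in place of $N$, at the cost of a factor $X^\eps$. By \eqref{eq:Dtrivial}, the moduli $q\le MX^{-3\eta}$ contribute $O(YX^{-3\eta+\eps})$.

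By Lemma \ref{lem:smooth}, every other $q\in\mathcal R(X)$ is a product $rs$ with $MX^{-4\eta}<r\le MX^{-3\eta}$. We split into ranges $r\sim R$ and $s\sim S$, where
\[
MX^{-4\eta}\le R\le MX^{-3\eta},\qquad RS\le X^{0.501}.
\]
Take $y=X^\eta$ and $\Delta=X^{0.00205}$. Then $\Delta^{64}=X^{0.1312}\le R$, and
\[
2y^2RS\Delta^{70}\le2X^{0.6445+2\eta}\le X^{0.648-16\eta}\le R^4.
\]
So \eqref{eq:Bconditions} holds. By Proposition \ref{prop:B}, each range contributes
\[
\ll X^\eps\Big(Y\Big(\frac RM\Big)^{1/2}+Y^{1/2}\Big(\frac MR\Big)^{1/2}\frac{RS}{\Delta^{1/2}}\Big)\ll X^\eps\big(YX^{-3\eta/2}+Y^{1/2}X^{0.499975+2\eta}\big).
\]
As $\eta=10^{-6}$, this is also acceptable.
\end{proof}

\section{Proofs of the corollaries}\label{sec:corollaries}

\begin{proof}[Proof of Corollary \ref{cor:almostall}]
Take $Q=X^\theta$ and $D=X^{4\theta-2+6\kappa}$, with $\kappa>0$ small. Since $\theta<6/11$, we have $D^3=o(Q)$ and $X^{1/2}Q^{7/8}\le X^{43/44}$. The right side of \eqref{eq:GL3} is therefore $O(X^{1-2\kappa})$. Hence \eqref{eq:individual} fails for only $O(QX^{-\kappa})$ elements of $\mathcal Q(Q,D)$.

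Let $D^3\le q\le Q$ be a modulus outside $\mathcal Q(Q,D)$, and let $p$ be its largest prime factor. If $p<D$, then $q$ has a divisor in $[D,D^2)$, whose cofactor is at least $D$. This is impossible. Thus $p\ge D$, and so $q/p<D$. By the prime number theorem, the number of such $q$ is at most
\[
(1+o(1))\sum_{s<D}\frac Q{s\log(Q/s)}=\Big(\log\frac\theta{2-3\theta-6\kappa}+o(1)\Big)Q.
\]
For small $\kappa$ and large $X$, the total number of exceptions is less than $CQ$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:RS}]
By \cite{GJ}, $\pi=\mathrm{sym}^2f$ is cuspidal of conductor $1$. We have
\[
\lambda_f(n)^2=\sum_{d^2k=n}\mu(d)(1*\lambda)(k).
\]
Let $D=X^{0.0025}$. By Proposition \ref{prop:final} with $Y=X/d^2$, the terms $d\le D$ contribute
\[
\ll\sum_{d\le D}d^{-1}X^{1-3\eta/2+\eps}\ll X^{1-\eta}.
\]

Let $b(n)$ be the sum of the terms with $d>D$. The divisor bound and \eqref{eq:RS} give $\sum_{n\le2X}|b(n)|^2\ll X^{1+\eps}/D$. Put $Q=X^{0.501}$. For any classes $a_q$, Cauchy's inequality gives
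\[
\sum_{q\le Q}\ \sum_{\substack{n\le2X\\ n\equiv a_q\md q}}|b(n)|\ll\Big(\frac{X^{1+\eps}}D\Big)^{1/2}\Big(\sum_{q_1,q_2\le Q}\Big(\frac X{[q_1,q_2]}+1\Big)\Big)^{1/2}\ll\frac{X^{1/2+\eps}Q}{D^{1/2}}=X^{0.99975+\eps}.
\]
The same bound therefore holds for $\sum_{q\le Q}E_b(X;q)$, and the corollary follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:quartic}]
We have $\zeta_K(w)=\zeta(w)L(w,\rho)$, where $\rho$ is the irreducible three-dimensional standard representation of $A_4$ or $S_4$. Its conductor is the absolute value of the discriminant of $K$. The representation $\rho$ is induced from a character of a subgroup of index $3$. By \cite{JPSS}, $L(w,\rho)=L(w,\pi)$ for a cuspidal $\pi$ on $GL_3$. Thus $r_K=1*\lambda$, and Theorem \ref{thm:deg4} applies.
\end{proof}

\end{document}
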